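\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[a4paper,margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{MTH}{Main Theorem}
\newtheorem*{CTH}{Converse Theorem}
\newtheorem*{Kor}{Corollary}

\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\sg}{sg}
\newcommand{\E}{{\mathscr E}}
\newcommand{\F}{{\mathscr F}}
\newcommand{\G}{{\mathscr G}}
\newcommand{\M}{{\mathscr M}}
\newcommand{\LL}{{\mathscr L}}
\newcommand{\OO}{{\mathscr O}}
\newcommand{\RR}{{\mathscr R}}
\newcommand{\fF}{{\mathfrak F}}
\newcommand{\fX}{{\mathfrak X}}
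\newcommand{\fL}{{\mathfrak L}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\eps}{\varepsilon}
\newcommand{\git}{/\hskip-3pt/}

\title[The Mumford--Thaddeus principle and its converse]
{The Mumford--Thaddeus principle for pure sheaves at arbitrary walls and in arbitrary characteristic, and its converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective scheme over a Noetherian ring. We study the moduli spaces of Gieseker semistable pure sheaves on $X$ as the polarization moves in a compact set of real ample classes. We prove that the sheaves involved form a bounded family and that all the moduli spaces are projective. Every wall, rational or not, is crossed by a finite sequence of $\Gm$-flips in which each intermediate space is again a moduli space of sheaves. Conversely, any two general quotients of a projective scheme by $\Gm$ appear, as unions of connected components, in a change of polarization for stable vector bundles on a smooth rational variety. In particular, every birational map between projective varieties is induced by a change of polarization.
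\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a Noetherian affine scheme and $X$ any projective $S$-scheme. Fix a lattice $N$ with a homomorphism $N\to\Pic X$ whose image contains an ample line bundle. Over an algebraically closed field, one may take a lattice which maps isomorphically onto $\Num(X)$. The ample elements of $N$ span an open cone $\Amp\subset N_\R$, whose points will be called \emph{polarizations}. Unless we say otherwise, a \emph{sheaf} is a coherent sheaf on a geometric fibre $X_k$. Its \emph{Hilbert form} $\chi_\E(D):=\chi(\E(D))$ is a polynomial of degree $\dim\E$, which we view as a function on $N_\R$. We fix the Hilbert form $p$ of a sheaf of dimension $d\ge1$. For a polarization $H$ and a $d$-dimensional sheaf $\F$, write
\[
\chi_\F(tH)=r_H(\F)\Bigl(\frac{t^d}{d!}+\mu_H(\F)\frac{t^{d-1}}{(d-1)!}+\cdots\Bigr).
\]
A pure $d$-dimensional sheaf $\E$ is \emph{Gieseker $H$-(semi)stable} if all subsheaves $0\ne\F\subsetneq\E$ satisfy $\chi_\F(tH)/r_H(\F)\ (\le)\ \chi_\E(tH)/r_H(\E)$ for $t\gg0$. It is \emph{slope $H$-(semi)stable} if the saturated ones satisfy $\mu_H(\F)\ (\le)\ \mu_H(\E)$. By a \emph{moduli space} we mean an $S$-scheme which corepresents the functor of flat families of semistable sheaves with Hilbert form $p$ and whose geometric points are their S-equivalence classes. We are concerned with the dependence of the Gieseker moduli space $\M_H=\M_H(p)$ on $H$.

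For torsion free sheaves on complex surfaces, the spaces $\M_H$ are related by flips through moduli spaces of twisted semistable sheaves (\cite{MW}, \cite{EG}). On complex projective manifolds of any dimension, Schmitt \cite{Sch} showed that a segment of polarizations meets finitely many walls and that the rational ones are crossed by $\mathbb C^*$-flips. He also discovered irrational walls, to which his method does not apply. The strongest later results are due to Greb, Ross, and Toma, all in characteristic zero. They obtain the moduli spaces for two rational polarizations as quotients of one master space \cite{GRT3}. For torsion free sheaves on manifolds, they prove projectivity of $\M_H$ for real $H$ on threefolds \cite{GRT1}, and off certain walls in general \cite{GRT2}. The intermediate quotients are identified with moduli spaces of sheaves for certain wall crossings on threefolds in \cite{GRT2}, and the corresponding problem in higher dimensions is left open in \cite{GRT3}.

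Even the boundedness which underlies the existence of walls has been available only in part. It is proved for torsion free sheaves on manifolds in \cite{GT} and \cite{GRT1}. For pure sheaves, Pavel, Ross, and Toma \cite{PRT} settle the case $d=2$. For $d>2$ they treat special compact sets in characteristic zero, and they ask about positive characteristic. Assuming boundedness, chamber structures and, in characteristic zero, proper algebraic moduli spaces are constructed in \cite{MPT}.

We remove these restrictions. The intermediate spaces belong to the following extension of the twisted semistability of \cite{MW}. Let $\theta(\F)=\sum_{D\in N}c_D\chi_\F(D)$ be a finite sum with rational coefficients which vanishes when $\chi_\F=p$. A sheaf $\E$ with Hilbert form $p$ is \emph{$(H,\theta)$-(semi)stable} if it is slope $H$-semistable and $\theta(\F)\ (\le)\ 0$ for all saturated $0\ne\F\subsetneq\E$ with $\mu_H(\F)=\mu_H(\E)$. S-equivalence is defined by maximal chains of such subsheaves with $\theta(\F)=0$.

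\begin{MTH}
Let $\Delta\subset\Amp$ be compact. Let $\fF(\Delta)$ be the family of sheaves with Hilbert form $p$, on all geometric fibres of $X$, which are slope $H$-semistable for some $H\in\Delta$.

{\rm i)} The family $\fF(\Delta)$ is bounded. There are finitely many homogeneous polynomials on $N_\R$ with rational coefficients such that, for $H\in\Delta$, Gieseker $H$-(semi)stability depends only on their signs at $H$.

{\rm ii)} For every $H\in\Delta$, the moduli space $\M_H$ exists and is projective over $S$. All these spaces are GIT quotients of a single affine $S$-scheme by a product of general linear groups.

{\rm iii)} Every $H\in\Delta$ has a neighbourhood $\Delta(H)$ in $\Delta$ with the following property. Given $H_0,H_1\in\Delta(H)$, there are forms $\theta_0,\theta_1$ such that $(H,\theta_i)$-(semi)stability is Gieseker $H_i$-(semi)stability. Moreover, there are a projective $S$-scheme $\fX$ with a $\Gm$-action and fractional linearizations $\sigma_t$ in an ample line bundle $\fL$ such that, for every $t\in[0,1]\cap\Q$, the quotient $\fX\git_{\sigma_t}\Gm$ is the moduli space of $(H,(1-t)\theta_0+t\theta_1)$-semistable sheaves.
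\end{MTH}

Here and below, $\sigma_t$ is a fixed linearization twisted by a rational character proportional to $t$. For a segment, we obtain the statement of \cite{Sch} with no condition on the wall, the scheme, or the characteristic.

\begin{Kor}
The segment between any two polarizations contains a finite set $w$ outside of which Gieseker (semi)stability is locally constant. For each $H\in w$, rational or not, $\M_H$ and the moduli spaces of the adjacent intervals are connected by finite sequences of $\Gm$-flips through projective moduli spaces of sheaves.
\end{Kor}

It is natural to ask whether these flips have any special structure. The next result shows that in general they do not. Call $t$ \emph{regular} if the semistable locus of $\sigma_{t'}$ is the same for all $t'$ near $t$. This excludes only finitely many values.

\begin{CTH}
Let $\fX$ be a projective scheme over an algebraically closed field $k$, with a $\Gm$-action linearized in an ample line bundle, and let $t_0\neq t_1$ be regular rational numbers. Then there are a smooth rational projective variety $X$, rational polarizations $H_0,H_1$, and vector bundles $\E_y$ on $X$, $y\in\fX(k)$, with a common Hilbert form $p$, such that the following holds for $i=0,1$. The bundle $\E_y$ is Gieseker $H_i$-semistable if and only if $y$ is $\sigma_{t_i}$-semistable, and it is then slope $H_i$-stable. The assignment $y\mapsto\E_y$ induces an isomorphism of $\fX\git_{\sigma_{t_i}}\Gm$ onto an open and closed subscheme of $\M_{H_i}(p)$.

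In particular, every birational map between projective varieties over $k$ is the map $[\E]\mapsto[\E]$ between connected components of two such moduli spaces.
\end{CTH}

We make no claim about the remaining components of these moduli spaces. Nor do we claim that the intermediate spaces in the Main Theorem are multi-Gieseker moduli spaces in the sense of \cite{GRT2}.

The first section proves a weak Bogomolov inequality for pure sheaves and deduces boundedness. Its induction by means of pencils is modelled on Langer's \cite{La1}, and the device of changing one polarization at a time is used in \cite{GT} and \cite{PRT}. The second section follows the quiver method of \cite{ACK} and \cite{GRT1}, with two changes. Vector bundles take the place of line bundles, so that real polarizations can be reached, and a theorem of Maclagan \cite{Mac} takes the place of the Le Potier--Simpson estimate. The third section proves the converse, starting from a construction of Orlov \cite{Or}.

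\section{Preparations}

\subsection{Degrees and filtrations}
In this subsection and the next, sheaves may live on $X_k$ for any infinite field $k$ over $S$. For $D\in N_\R$, let $\partial_D$ be the derivative in the direction $D$, and extend this to $\partial_\Gamma$ for $\Gamma$ in the symmetric algebra of $N_\R$. If $\dim\F\le j$, then $\partial_{D_1\cdots D_j}\chi_\F$ is the intersection number $D_1\cdots D_j.[\F]$ with the $j$-dimensional cycle of $\F$. For $\Gamma$ of degree $d-1$ and $\dim\E\le d$, put
\[
\deg_\Gamma\E:=\partial_\Gamma\chi_\E(0),\qquad
\md_\Gamma\E:=\sup\{\,\deg_\Gamma\F\mid\F\subset\E\,\}\ \ge 0 .
\]
The maximal degree $\md_\Gamma\E$ is subadditive and positively homogeneous in $\Gamma$.

We fix a very ample $L\in N$ and call $L^d.[\F]$ the \emph{multiplicity} of $\F$. If the $D_i$ stay in a compact set, then $|D_1\cdots D_d.[\F]|$ is at most a constant times the multiplicity. If this compact set lies in $\Amp$, the intersection number is also at least a positive constant times the multiplicity.

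We use two known boundedness results. In both, $A\in N$ is very ample.
\begin{itemize}
\item[(L)] (\cite{La1}, Thm.~4.4; see also \cite{La2}.) The pure $d$-dimensional sheaves with a given polynomial $\chi_\E(tA)$ and a given upper bound for the slopes $\mu_A$ of their subsheaves form a bounded family. If $d=2$, it suffices to fix the two leading coefficients and to bound the constant term from below.
\item[(G)] (\cite{Gr}, Lemme~2.5.) The saturated subsheaves of the members of a bounded family of pure $d$-dimensional sheaves form a bounded family, provided $\deg_{A^{d-1}}$ is bounded from below on them.
\end{itemize}
Harder--Narasimhan filtrations with respect to $A$ commute with field extensions (\cite{HL}, Thm.~1.3.7). Thus (L) also applies over fields which are not algebraically closed.

The next two lemmas hold on every projective scheme over $k$ equipped with a lattice of line bundles. A \emph{semi-ample class} is a positive rational multiple of a globally generated element of the lattice.

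\begin{Lem}\label{finite}
If $\Gamma$ is a product of $d-1$ semi-ample classes and $\dim\E\le d$, then $\md_\Gamma\E<\infty$.
\end{Lem}

\begin{proof}
We may assume $\Gamma=D_1\cdots D_{d-1}$ with $D_i$ globally generated. Let $C$ be the intersection of the generic members of the systems $|D_i|$, defined over a purely transcendental extension of $k$. Their equations form a regular sequence on each sheaf defined over $k$. So $\F\subset\E$ gives an inclusion $\F_{|C}\subset\E_{|C}$ of sheaves of dimension at most one, and
\[
\deg_\Gamma\F-\tfrac12\textstyle\sum_i\Gamma D_i.[\F]=\chi(\F_{|C})\le h^0(\E_{|C}).
\]
There are only finitely many possibilities for the cycle $[\F]$.
\end{proof}

Let $d\ge2$, and let $\Omega$ be a product of $d-2$ semi-ample classes. For $\dim\F\le d$, the polynomial
\[
q_\F:=\partial_\Omega\chi_\F
\]
has degree at most two and is additive in $\F$. Let $\E$ be pure of dimension $d$ and $x\in N_\R$. We say that the pair $(\E,x)$ is \emph{$A$-balanced} if
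\[
\partial_Aq_\E(x)=0\qquad\text{and}\qquad\partial_Aq_\F(x)\le0\quad\text{for all }\F\subset\E .
\]
In other words, the formal twist $\E(x)$ is semistable of degree zero with respect to $\Omega A$.

\begin{Lem}\label{abel}
Let $\E$ be pure of dimension $d$ and $x\in N_\R$. Let $A,B$ be semi-ample classes such that $\Omega AB$ is positive on each component of the support of $\E$. Then there are a filtration $0=\E_0\subset\dots\subset\E_l=\E$ with pure $d$-dimensional factors $\G_i$ and real numbers $\nu_1>\dots>\nu_l$ such that the pairs $(\G_i,x-\nu_iB)$ are $A$-balanced and $\partial_Aq_\F(x)\le\nu_1\,\Omega AB.[\F]$ for all $\F\subset\E$. Moreover,
\begin{equation}\label{eq:abel}
\begin{split}
q_\E(x)+\frac12\sum_i\nu_i^2\,\Omega B^2.[\G_i]
={}&\sum_iq_{\G_i}(x-\nu_iB)\\
&+\sum_{i<l}(\nu_i-\nu_{i+1})\,\partial_Bq_{\E_i}(x)+\nu_l\,\partial_Bq_\E(x).
\end{split}
\end{equation}
In particular, if $(\E,x)$ is $B$-balanced, then $q_\E(x)\le\sum_iq_{\G_i}(x-\nu_iB)$.
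\end{Lem}

\begin{proof}
For $0\ne\F\subset\E$, consider the slope
\[
\nu(\F):=\frac{\partial_Aq_\F(x)}{\partial_A\partial_Bq_\F}=\frac{\deg_{\Omega A}\F+\Omega Ax.[\F]}{\Omega AB.[\F]}.
\]
The numbers $\deg_{\Omega A}\F$ lie in a discrete group and are bounded above, and $[\F]$ takes finitely many values. Hence $\nu$ attains its maximum. Saturation does not decrease $\nu$. So the usual construction yields a Harder--Narasimhan filtration for $\nu$, with slopes $\nu_1>\dots>\nu_l$. Since $\partial_Aq_\F(x-\nu_iB)=(\nu(\F)-\nu_i)\,\Omega AB.[\F]$ for $0\neq\F\subset\G_i$, the pairs are balanced. Taylor's formula gives
\[
q_{\G_i}(x-\nu_iB)=q_{\G_i}(x)-\nu_i\,\partial_Bq_{\G_i}(x)+\tfrac12\nu_i^2\,\Omega B^2.[\G_i].
\]
Adding these equations and summing by parts, we find \eqref{eq:abel}.
\end{proof}

\subsection{A weak Bogomolov inequality}

\begin{Prop}\label{bog}
Let $d\ge2$. Let $\Omega$ be a product of $d-2$ rational polarizations, $A$ a rational polarization, and $r$ an integer. There is a constant $\beta\ge0$, independent of the field $k$, such that $q_\E(x)\le\beta$ for every $A$-balanced pair $(\E,x)$ with $\E$ of multiplicity at most $r$.
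\end{Prop}

\begin{proof}
After scaling, all the given polarizations are very ample elements of $N$. We use induction on $d$ and, for fixed $d$, on $r$. There is nothing to prove for $r=0$.

Let $d=2$, so that $q_\E=\chi_\E$. Fix a basis of $N$, and let $D$ run through the vertices of a unit cube containing $x$. The degree $\deg_A\E(D)$ is bounded, and the degrees of the subsheaves of $\E(D)$ are bounded above, uniformly in $(\E,x)$. By (L), those $\E(D)$ which have $\chi(\E(D))\ge0$ form a bounded family. So $\chi_\E(D)$ is uniformly bounded above. On the cube, $\chi_\E$ differs from an affine function by a bounded amount. Hence $\chi_\E(x)$ is bounded above, too.

Let $d\ge3$. By the last assertion of Lemma~\ref{abel}, the proposition for one $A$ implies it for all others. We may therefore assume $\Omega=\Omega'A$. Let $(\E,x)$ be $A$-balanced of multiplicity at most $r$.

\emph{Step 1: A pencil.} Choose sections $s_0,s_1$ of $A$ on $X_k$ which form a regular sequence on $\E$. Their common zero locus $Y$ meets the support of $\E$ in dimension at most $d-2$. Let $\widetilde X\subset X_k\times\PP^1$ be given by $u_0s_1=u_1s_0$, let $\pi\colon\widetilde X\to X_k$ be the projection, and put $\widetilde\E:=\pi^*\E$. On $\widetilde X$ we use the lattice $N\oplus\Z f$, where $f$ stands for $\OO_{\PP^1}(1)$. The exact sequence
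\[
0\to\E(-A)\boxtimes\OO(-1)\to\E\boxtimes\OO\to\widetilde\E\to0
\]
shows that $R\pi_*\widetilde\E=\E$.

At a point of $Y\times\PP^1$, the equation of $\widetilde X$ and one of $s_0,s_1$ form a regular sequence on $\E\boxtimes\OO$. So $\widetilde\E$ has no associated points over $Y$. Since $\pi$ is an isomorphism away from $Y$, the sheaf $\widetilde\E$ is pure of dimension $d$. On each component $W$ of its support, $A-f$ is represented by an effective divisor lying over $Y$. Together with $f^2=0$, this gives
\begin{equation}\label{eq:pencil}
\Omega Af.W=\Omega A^2.W>0,\qquad\Omega(f-A)^2.W=-\Omega A^2.W .
\end{equation}

Let $\G$ be a pure $d$-dimensional subquotient of $\widetilde\E$. For $j\in\Z$, the sheaf $\G^j:=\pi_*(\G(jf))$ is pure of the same multiplicity as $\G$. The sheaf $R^1\pi_*(\G(jf))$ has dimension at most $d-2$, and there are no further direct images. Therefore
\begin{equation}\label{eq:leray}
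q_{\G^j}(y)-q_\G(y+jf)\quad\text{is non-negative and independent of }y\in N_\R .
\end{equation}
Applying this with $j=0$ to the subsheaves of $\widetilde\E$, we see that $(\widetilde\E,x)$ is $A$-balanced.

\emph{Step 2: Subquotients of smaller multiplicity.} Suppose that $\G$ as above has multiplicity less than $r$ and that $(\G,z)$ is $A$-balanced. Write $z=y+t(f-A)$ with $y\in N_\R$ and $t\in\R$. By \eqref{eq:pencil}, the functions $\partial_Aq_\F$, $\F\subset\G$, are constant in the direction $f-A$. So $(\G,y+j(f-A))$ is $A$-balanced for every $j\in\Z$.

Each subsheaf of $\G^j$ is contained in some $\F^j$, $\F\subset\G$, with quotient supported on $Y$: take for $\F(jf)$ the image of its pullback. By \eqref{eq:leray}, the pair $(\G^j,y-jA)$ is thus $A$-balanced. The induction on $r$ and \eqref{eq:leray} now bound $q_\G(y+j(f-A))$ from above, uniformly in $j\in\Z$. As a function of $j$, this is a quadratic polynomial whose leading coefficient is bounded, by \eqref{eq:pencil}. Hence $q_\G(z)\le\beta_1$, with $\beta_1\geq 0$ depending only on $\Omega$ and $r$.

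Lemma~\ref{abel}, with $B=f$, then gives $q_\G(z)\le r\beta_1$ for all $f$-balanced pairs $(\G,z)$ with $\G$ a pure subquotient of $\widetilde\E$ of multiplicity less than $r$.

\emph{Step 3: Conclusion.} Apply Lemma~\ref{abel} to $(\widetilde\E,x)$, with $(f,A)$ in place of $(A,B)$. If $l\ge2$, all factors have multiplicity less than $r$, and Step 2 yields $q_\E(x)=q_{\widetilde\E}(x)\le r^2\beta_1$.

Suppose $l=1$, so that $(\widetilde\E,x-\nu_1A)$ is $f$-balanced. For $\F\subset\widetilde\E$, let $\F'$ be its restriction to the generic fibre over $\PP^1$, a sheaf on $X_{k(\PP^1)}$. Riemann--Roch on $\PP^1$ gives $\partial_f\chi_\F=\chi_{\F'}$. The restriction $\E'$ of $\widetilde\E$ is pure of dimension $d-1$ and has bounded multiplicity, and all its subsheaves are of the form $\F'$. Furthermore $\chi_{\E'}(y)=\chi_\E(y)-\chi_\E(y-A)$. Consequently $\partial_fq_{\widetilde\E}(y)=\partial_Aq_\E(y-A/2)$, which forces $\nu_1=-1/2$. So $(\E',x+A/2)$ is $A$-balanced with respect to $\Omega'$. The induction on $d$ bounds
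\[
\partial_{\Omega'}\chi_{\E'}(x+A/2)=q_\E(x)+\tfrac1{24}\,\Omega A^2.[\E]
\]
from above, and hence it bounds $q_\E(x)$.
\end{proof}

\subsection{Uniform boundedness}
We have no control over $\beta$ when $\Omega$ approaches a real class. What saves us is that $\beta$ enters only the additive constant in the following estimate.

\begin{Lem}\label{compare}
Let $d\geq2$, and let $C\subset\Amp$ be compact. There is a constant $\kappa=\kappa(C,p)$ with the following property. For any two products $\Gamma,\Gamma'$ of $d-1$ rational points of $C$, there is a constant $c(\Gamma,\Gamma')$ such that
\[
\md_{\Gamma'}\E\le\kappa\md_\Gamma\E+c(\Gamma,\Gamma')
\]
for all pure sheaves $\E$ with Hilbert form $p$.
\end{Lem}

\begin{proof}
Changing one factor at a time, we reduce to $\Gamma=\Omega B$ and $\Gamma'=\Omega A$. Let $r$ be the multiplicity of $\E$. Choose $c\ge1$ with $1/c\le D_1\cdots D_d.[\F]\le c$ for all $D_i\in C$ and all $d$-dimensional $\F$ of multiplicity at most $r$. Apply Lemma~\ref{abel} with $x=0$, and set $\nu:=\max|\nu_i|$. By \eqref{eq:abel} and Proposition~\ref{bog},
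\[
q_\E(0)+\frac{\nu^2}{2c}\ \le\ r\beta+2\nu\md_\Gamma\E+\nu\,|\deg_\Gamma\E| .
\]
The numbers $q_\E(0)$ and $\deg_\Gamma\E$ are determined by $p$. So $\nu\le4c\md_\Gamma\E+c'$, with $c'$ independent of $\E$. Finally, $\md_{\Gamma'}\E\le c\nu$. In the general case we may thus take $\kappa=(4c^2)^{d-1}$.
\end{proof}

\begin{Thm}\label{bounded}
The family $\fF(\Delta)$ is bounded.
\end{Thm}

\begin{proof}
If $\E$ is slope $H$-semistable, then $\md_{H^{d-1}}\E\le|\deg_{H^{d-1}}\E|$, which is bounded for $H\in\Delta$. For $d=1$ the degree does not depend on $H$, and (L) applies at once. Let $d\ge2$. It suffices to treat a neighbourhood of a given $H_*\in\Amp$.

Choose a basis $L_1,\dots,L_\rho$ of $N_\Q$, consisting of very ample elements of $N$, in which $H_*$ has positive coordinates. Write $L^I$ for the monomials of degree $d-1$ in this basis. Let $C\subset\Amp$ be a compact set containing the $L_j$ and a neighbourhood of $H_*$, and let $\kappa$ be as in Lemma~\ref{compare}. Now choose a rational $A\in C$ whose coordinates are slightly larger than those of $H_*$. If $A$ is close enough to $H_*$, then for all $H$ in a neighbourhood of $H_*$
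\[
A^{d-1}=H^{d-1}+\sum_I\eps_IL^I\qquad\text{with}\quad\eps_I\ge0,\quad\kappa\sum_I\eps_I\le\tfrac12 .
\]
Subadditivity and Lemma~\ref{compare} give
\[
\md_{A^{d-1}}\E\ \le\ \md_{H^{d-1}}\E+\sum_I\eps_I\md_{L^I}\E\ \le\ \md_{H^{d-1}}\E+\tfrac12\md_{A^{d-1}}\E+c'',
\]
where $c''$ depends neither on $H$ nor on $\E$. Since $\md_{A^{d-1}}\E$ is finite, it is uniformly bounded for the sheaves in question. We conclude by (L).
\end{proof}

\subsection{Walls}\label{walls}
For a sheaf $\F$ of dimension at most $d$, put
\[
\delta_H(\F):=\deg_{H^{d-1}}\F-\mu_H(p)\,r_H(\F),\qquad
g_\F(H,t):=r_H(p)\,\chi_\F(tH)-r_H(\F)\,p(tH).
\]
Let $\sg_H(\F)\in\{-1,0,1\}$ be the sign of $g_\F(H,t)$ for $t\gg0$. It equals the sign of $\delta_H(\F)$ whenever $\delta_H(\F)\neq0$. A subsheaf $\F$ of a pure sheaf $\E$ with Hilbert form $p$ is called \emph{relevant} if it is saturated and $\delta_H(\F)\ge0$ for some $H\in\Delta$. This includes $0$ and $\E$.

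\begin{Lem}\label{relevant}
The relevant subsheaves of the members of a bounded family of pure sheaves with Hilbert form $p$ form a bounded family. Membership in $\fF(\Delta)$ is an open condition in flat families.
\end{Lem}

\begin{proof}
For $d=1$, the first assertion is (G). Let $d\ge2$. After subdividing $\Delta$, we may write $H^{d-1}=\sum c_I(H)L^I$ as above, with $c_I$ continuous and positive on $\Delta$. On a bounded family, $\md_{L_1^{d-1}}$ is bounded, and so are all $\md_{L^I}$, by Lemma~\ref{compare}. If $\delta_H(\F)\ge0$, then $\sum c_I(H)\deg_{L^I}\F$ is bounded below, while each summand is bounded above. So $\deg_{L_1^{d-1}}\F$ is bounded below, and (G) applies.

Purity is open in a flat family, and the Hilbert form is locally constant. Fix $H\in\Delta$. By the first assertion, the pure fibres which are not slope $H$-semistable form the image of finitely many proper relative Quot schemes. Thus slope $H$-semistability is open, and we take the union over $H$.
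\end{proof}

From now on, $\fF:=\fF(\Delta)$, and relevant subsheaves are taken in members of $\fF$. They have only finitely many Hilbert forms. The coefficients of the powers of $t$ in the corresponding $g_\F(H,t)$ are finitely many homogeneous polynomials in $H$ with rational coefficients. Two points of $\Delta$ have the same \emph{type} if each of these polynomials has the same sign at both.

For $H\in\Delta$, a sheaf $\E$ with Hilbert form $p$ is Gieseker $H$-(semi)stable if and only if it lies in $\fF$ and $\sg_H(\F)\ (\le)\ 0$ for all relevant $0\neq\F\subsetneq\E$. This condition depends only on the type of $H$, which proves part i) of the Main Theorem.

Let $\Delta(H)$ be the set of those $H'\in\Delta$ for which $\delta_{H'}(\F)$ has the sign of $\delta_H(\F)$, for every relevant $\F$ with $\delta_H(\F)\ne0$. It is an open neighbourhood of $H$ in $\Delta$. For a saturated subsheaf which is not relevant, both signs are negative. In particular, for $H'\in\Delta(H)$, slope $H'$-semistable sheaves with Hilbert form $p$ are slope $H$-semistable.

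\section{Crossing a wall}

Choose representatives $A_1,\dots,A_s\in\Delta$ for the types. They need not be rational. Choose very ample $L_1,\dots,L_\rho\in N$, this time not necessarily independent, which span $N_\R$ and for which every $A_i$ is a combination of the $L_j$ with positive coefficients. We fix such coefficients and regard $A_i$ as a point of $\R_{>0}^\rho$. A point of $\R^\rho$ and its image in $N_\R$ get the same name.

The $L_j$ embed $X$ into a product $P$ of $\rho$ projective spaces over $S$, and we view all sheaves as sheaves on the fibres of $P$. A sheaf is \emph{positive} if it is globally generated and has no higher cohomology. For a bounded family there is a $D_0\in\Z^\rho$ such that, for every member $\E$, the twists $\E(D)$ with $D\ge D_0$ (in each coordinate) are positive, and $\bigoplus_{D\ge D_0}H^0(\E(D))$ is generated in degree $D_0$ over the multigraded coordinate ring of $P_k$.

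\subsection{Real twists and vector bundles}
Let $\mathcal D$ be the algebra of differential operators with constant coefficients on $N_\R$, acting on the polynomials of degree at most $d$. A vector bundle $V$ on $P$ has \emph{symbol} $\ell\in\mathcal D$ if $\chi_{\F\otimes V}=\ell\chi_\F$ for all sheaves $\F$ of dimension at most $d$ on the fibres of $X$. Symbols are additive in exact sequences and multiplicative in tensor products. The bundle $\OO(D)$ has the translation $e^{\partial_D}$ as symbol.

\begin{Lem}\label{bundles}
There are finitely many non-zero vector bundles $V_j$ on $P$, whose symbols are integral combinations of the $e^{\partial_D}$, $D\in\Z^\rho$, such that $e^{\partial_x}$ is an interior point of the convex cone spanned by these symbols for every $x\in[0,1]^\rho$.
\end{Lem}

\begin{proof}
Let $\mathcal C\subset\mathcal D$ be the convex cone spanned by all symbols of this kind. It is closed under multiplication. If $D\in\Z^\rho_{>0}$, the kernel of the evaluation map $\OO^{\oplus h}\to\OO(D)$ has symbol $h-e^{\partial_D}$. So $\mathcal C$ contains $1\pm\eps e^{\partial_D}$ for small $\eps$. These operators $e^{\partial_D}$ span $\mathcal D$, whence $1$ is an interior point of $\mathcal C$.

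Given $x$, the operator $e^{\partial_x/n}$ is therefore interior for large $n$. Multiplication by it is a linear automorphism of $\mathcal D$ which maps $\mathcal C$ into itself. Hence its $n$-th power $e^{\partial_x}$ is interior as well. An interior point of $\mathcal C$ is interior to the cone spanned by finitely many of the symbols, and $[0,1]^\rho$ is compact.
\end{proof}

For a large integer $m$, let $\mathcal U_m$ be the finite list of the bundles $V_j(\lfloor mA_i\rfloor)$, for all $i$ and $j$. By the lemma, each $e^{m\partial_{A_i}}$ is interior to the cone spanned by their symbols. So there are real numbers $a^m_{iU}$, \emph{all strictly positive}, with
\begin{equation}\label{eq:weights}
\varphi_{i,m}(\F):=\frac{\chi_\F(mA_i)}{p(mA_i)}=\sum_{U\in\mathcal U_m}a^m_{iU}\,\chi(\F\otimes U).
\end{equation}
As $m\to\infty$, this tends to $\varphi_{i,\infty}(\F):=r_{A_i}(\F)/r_{A_i}(p)$. For fixed $\F$ and large $m$, the sign of $\varphi_{i,m}(\F)-\varphi_{i,\infty}(\F)$ is $\sg_{A_i}(\F)$.

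\subsection{Counting sections}
The saturated subsheaves of members of $\fF$ which are not relevant will be called \emph{irrelevant}. In general they do not form a bounded family.

\begin{Lem}\label{domination}
There are a finite set $\mathfrak S$ of irrelevant subsheaves and a $D_0\in\Z^\rho$ with the following property. For every irrelevant $\F$, there is an $\F_0\in\mathfrak S$ such that $\chi_\F$ and $\chi_{\F_0}$ have the same part of degree $d$ and
\[
h^0(\F\otimes V_j(D))\le h^0(\F_0\otimes V_j(D))\qquad\text{for all $j$ and all }D\ge D_0 .
\]
\end{Lem}

\begin{proof}
The multiplicity of $\F$ is bounded, so the part of degree $d$ has finitely many possible values. We fix one. Choose $D_0$ as above for all the sheaves $\E\otimes V_j$, $\E\in\fF$. Then $\bigoplus_{D\ge D_0}H^0(\E\otimes V_j(D))$ is a quotient of a free module generated in degree $D_0$. The rank of the free module and the Hilbert function of the kernel depend only on $p$ and $j$.

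For $\F\subset\E$, take the preimage of $\bigoplus_{D\ge D_0}H^0(\F\otimes V_j(D))$ in the free module, and pass to its initial submodule for a fixed monomial order. Doing so for all $j$ attaches to $\F$ a tuple of monomial ideals, of fixed length and in a fixed set of variables. We regard these ideals as sets of monomials, so the ground field plays no role. An inclusion of tuples implies the asserted inequalities.

By \cite{Mac}, Thm.~1.1, every infinite set of monomial ideals has two members of which one contains the other. Together with the ascending chain condition, this says that monomial ideals are well-quasi-ordered by reverse inclusion. The same then holds for tuples of fixed length. So our set of tuples has finitely many maximal elements, and each tuple is contained in one of them. Let $\mathfrak S$ contain one subsheaf for each maximal tuple.
\end{proof}

\subsection{The comparison lemma}\label{comparison}
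We make three successive choices.

First, choose $m$ so large that the following holds for all $\F$ which are relevant or belong to $\mathfrak S$. The sheaves $\F\otimes U$, $U\in\mathcal U_m$, are positive, and $\varphi_{i,m}(\F)-\varphi_{i,\infty}(\F)$ has the sign $\sg_{A_i}(\F)$ for every $i$. For $\F\in\mathfrak S$, this sign is negative.

Second, choose $\eps>0$ such that $2\eps$ is smaller than all the weights $a^m_{iU}$ and than the absolute values of those of the above differences which are not zero.

Third, consider all the maps
\begin{equation}\label{eq:ev}
\bigoplus_{U\in\mathcal U_m}M_U\otimes U^\vee\longrightarrow\E,\qquad\E\in\fF,\quad M_U\subset H^0(\E\otimes U).
\end{equation}
Their kernels and images form bounded families, and every relevant subsheaf is such an image. Choose $n$ so large that these kernels and images, as well as the bundles $U^\vee$, become positive after tensoring with any $W\in\mathcal U_n$. We also require $|\varphi_{i,n}(\F')-\varphi_{i,\infty}(\F')|<\eps$ for all images $\F'$ and all $i$.

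Consider the quiver with vertex set $\mathcal U_m\sqcup\mathcal U_n$ and with $\Hom_P(U,W)$ as space of arrows from $U\in\mathcal U_m$ to $W\in\mathcal U_n$. These spaces are locally free over $S$ and commute with base change. A \emph{module} $M$ consists of vector spaces $M_U$, $M_W$ and linear maps $M_U\otimes\Hom_P(U,W)\to M_W$. A sheaf $\F$ defines the module
\[
\Phi\F:=\bigl(H^0(\F\otimes U),\,H^0(\F\otimes W)\bigr)_{U,W}.
\]
The modules $\Phi\E$, $\E\in\fF$, have a common dimension vector $\alpha$. For a vector $\theta$ indexed by the vertices, put $\theta(M):=\sum_v\theta_v\dim M_v$. Following King \cite{Ki}, we call $M$ \emph{$\theta$-(semi)stable} if $\theta(M)=0$ and $\theta(M')\ (\le)\ 0$ for all $0\ne M'\subsetneq M$.

\begin{Lem}\label{crucial}
There are rational vectors $\vartheta_1,\dots,\vartheta_s$ such that the following holds for every $\E\in\fF$.
\begin{enumerate}
\item If $\F\subset\E$ is relevant, then $\vartheta_i(\Phi\F)$ has the sign $\sg_{A_i}(\F)$.
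\item If a submodule $M\subset\Phi\E$ is not of the form $\Phi\F$ with $\F$ relevant, then there is a relevant $\F\subset\E$ such that $\vartheta_i(M)<\vartheta_i(\Phi\F)$ for all $i$ simultaneously.
\end{enumerate}
\end{Lem}

\begin{proof}
The assertions concern only the signs of the $\vartheta_i$ on integral vectors whose entries are bounded in absolute value by those of $\alpha$. Any such sign pattern of a real vector is also that of a rational vector. So it is enough to find real $\vartheta_i$. We take
\[
\vartheta_i(M):=\sum_{U\in\mathcal U_m}a^m_{iU}\dim M_U-\sum_{W\in\mathcal U_n}a^n_{iW}\dim M_W .
\]
For relevant $\F$, \eqref{eq:weights} gives $\vartheta_i(\Phi\F)=\varphi_{i,m}(\F)-\varphi_{i,n}(\F)$. If $\sg_{A_i}(\F)=0$, both terms equal $\varphi_{i,\infty}(\F)$. Otherwise the sign is correct by the choice of $\eps$. This proves (1).

Given $M$, let $\F'$ be the image of \eqref{eq:ev} and $\F$ its saturation. Then $M_U\subset H^0(\F\otimes U)$ and, by the choice of $n$, $M_W\supset H^0(\F'\otimes W)$. As $\varphi_{i,\infty}(\F')=\varphi_{i,\infty}(\F)$, we obtain
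\[
\vartheta_i(M)<\sum_Ua^m_{iU}\dim M_U-\varphi_{i,\infty}(\F)+\eps .
\]
There are three cases.

If $\F$ is irrelevant, take $\F_0$ from Lemma~\ref{domination}, where we may assume that $\lfloor mA_i\rfloor\ge D_0$ for all $i$. Then $\vartheta_i(M)<\varphi_{i,m}(\F_0)-\varphi_{i,\infty}(\F_0)+\eps<0$, and the zero subsheaf has the property required in (2).

If $\F$ is relevant and $M_U\ne H^0(\F\otimes U)$ for some $U$, then $\vartheta_i(M)<\vartheta_i(\Phi\F)-a^m_{iU}+2\eps<\vartheta_i(\Phi\F)$.

If $\F$ is relevant and $M_U=H^0(\F\otimes U)$ for all $U$, then $\F'=\F$ and $M\supset\Phi\F$. The two modules differ at some vertex $W$, and $a^n_{iW}>0$ gives $\vartheta_i(M)<\vartheta_i(\Phi\F)$.
\end{proof}

For $H'\in\Delta$ of the type of $A_i$, set $\theta(H'):=\vartheta_i$. For $H\in\Delta$, let $\Theta(H)$ be the set of rational convex combinations of the $\theta(H')$ with $H'\in\Delta(H)$. A vector $\theta\in\Theta(H)$ defines the form $\theta(\F):=\sum_U\theta_U\chi(\F\otimes U)+\sum_W\theta_W\chi(\F\otimes W)$. This is a form of the kind considered in the introduction, and it equals $\theta(\Phi\F)$ for relevant $\F$.

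\begin{Prop}\label{match}
Let $H\in\Delta$, $\theta\in\Theta(H)$, and $\E\in\fF$.
\begin{enumerate}
\item $\Phi\E$ is $\theta$-(semi)stable if and only if $\E$ is $(H,\theta)$-(semi)stable.
\item In the semistable case, $\Phi$ identifies the Jordan--H\"older filtrations of $\E$ with those of $\Phi\E$. The graded sheaf $\operatorname{gr}\E$ lies in $\fF$, and $\Phi(\operatorname{gr}\E)\cong\operatorname{gr}\Phi\E$.
\item If $\theta=\theta(H')$ with $H'\in\Delta(H)$, then $(H,\theta)$-(semi)stability is Gieseker $H'$-(semi)stability, with the same Jordan--H\"older filtrations.
\end{enumerate}
\end{Prop}

\begin{proof}
By Lemma~\ref{crucial}(2), the (semi)stability of $\Phi\E$ can be tested on the modules $\Phi\F$ with $\F$ relevant. In the semistable case, every submodule on which $\theta$ vanishes is of this form. If $\F$ is relevant and $\delta_H(\F)\ne0$, then $\theta(\F)$ has the sign of $\delta_H(\F)$, by Lemma~\ref{crucial}(1) and the definition of $\Delta(H)$. This gives (1) and the first claim of (2).

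The Jordan--H\"older factors of $\E$ are slope $H$-semistable of slope $\mu_H(p)$, so their sum lies in $\fF$. The twists of a relevant subsheaf by the bundles $U$ and $W$ have no $H^1$. Hence $\Phi$ commutes with the passage to the factors.

For $\theta=\theta(H')$, the sign of $\theta(\F)$ is $\sg_{H'}(\F)$ for all relevant $\F$. So (3) follows from (1), (2), and Section~\ref{walls}.
\end{proof}

\subsection{The parameter space}
Let $\Rep$ be the affine $S$-scheme of modules of dimension vector $\alpha$ with chosen bases. It carries an action of $G:=\prod_v\mathrm{GL}(\alpha_v)$. The following argument is that of \cite{ACK}.

\begin{Lem}\label{embedding}
The functor $\Phi$ identifies the stack of flat families of sheaves in $\fF$ with $[Z^\circ/G]$, for a $G$-invariant locally closed subscheme $Z^\circ\subset\Rep$.
\end{Lem}

\begin{proof}
On $P$, the functor $\Phi$ has a left adjoint $\Psi$ which commutes with base change. The sheaf $\Psi M$ is the cokernel of the difference of the two natural maps
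\[
\bigoplus_{U,W}M_U\otimes\Hom_P(U,W)\otimes W^\vee\longrightarrow\bigoplus_UM_U\otimes U^\vee\ \oplus\ \bigoplus_WM_W\otimes W^\vee .
\]
Let $\E$ be a flat family of sheaves in $\fF$. By cohomology and base change, $M:=\Phi\E$ is locally free, and \eqref{eq:ev} is surjective with flat kernel $\mathscr K$. The fibres of $\mathscr K\otimes W$ are positive. So $\bigoplus_UM_U\otimes\Hom_P(U,W)\to M_W$ is surjective, and its kernel is the direct image of $\mathscr K\otimes W$, which generates $\mathscr K\otimes W$. It follows that $\Psi\Phi\E=(\bigoplus_UM_U\otimes U^\vee)/\mathscr K=\E$. Thus $\Phi$ is fully faithful on such families.

Now let $M$ be the universal module on $\Rep$. Take the flattening stratum on which $\Psi M$ has the Hilbert polynomial prescribed by $p$, and in it the closed subscheme over which $\Psi M$ is annihilated by the ideal of $X$. Let $Z^\circ$ be the subset where the fibres belong to $\fF$ and $M\to\Phi\Psi M$ is an isomorphism. It is open, by Lemma~\ref{relevant}. A morphism to $\Rep$ factors through $Z^\circ$ exactly when its module has the form $\Phi\E$.
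\end{proof}

Let $Z$ be the scheme-theoretic closure of $Z^\circ$ in $\Rep$. It is affine and $G$-invariant, and $Z^\circ$ is open and dense in it. For integral $\theta$, let $\OO(Z)_\theta$ consist of the functions with $f(gz)=\prod_v\det(g_v)^{-\theta_v}f(z)$.

We recall what GIT provides. See \cite{Ki} for modules over a field, and \cite{Se} and \cite{Al} for quotients over a Noetherian base. Rings of $G$-invariants of affine $S$-schemes of finite type are finitely generated. For rational $\theta$ with $\theta(\alpha)=0$, the $\theta$-semistable modules form the open subset $Z^\theta\subset Z$ where some element of some $\OO(Z)_{j\theta}$, $j>0$, does not vanish. The morphism
\[
Z^\theta\longrightarrow Z\git_\theta G:=\Proj\bigoplus\nolimits_{j\ge0}\OO(Z)_{j\theta}
\]
is a categorical quotient. Its geometric points are the S-equivalence classes of modules in $Z^\theta$, and $\operatorname{gr}M$ lies in the orbit closure of $M$. The quotient is projective over $S$, because a subgroup $\Gm\subset G$ scales all arrows, so that $\OO(Z)^G$ is a quotient of $\OO(S)$.

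\subsection{Semistable reduction}
We have to show that the closure has not introduced new semistable points. Below, $R$ is a discrete valuation ring over $S$, with fraction field $K$ and uniformizer $\varpi$. Semistability refers to geometric fibres, and \emph{extending $R$} means replacing it by a discrete valuation ring which dominates it. We use Langton's theorem in the following form (\cite{Lt}; \cite{HL}, Thm.~2.B.1; for mixed characteristic, \cite{La2}). If $H'$ is rational, then, after extending $R$, a Gieseker $H'$-semistable sheaf on $X_K$ has an $R$-flat model with Gieseker $H'$-semistable special fibre.

\begin{Lem}\label{langton}
Let $H$ be any polarization and $\E$ a slope $H$-semistable sheaf of dimension $d$ on $X_K$. After extending $R$, it has an $R$-flat model with slope $H$-semistable special fibre.
\end{Lem}

\begin{proof}
We use induction on the multiplicity. Apply Section~\ref{walls} to the Hilbert form of $\E$ and a compact neighbourhood $\Delta'$ of $H$, and pick a rational $H'\in\Delta'(H)$. If $\E$ is Gieseker $H'$-semistable, Langton's theorem provides the model.

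Otherwise, let $\F$ be the maximal destabilizing subsheaf for $H'$. Since $\delta_{H'}(\F)\ge0$ and $\delta_H(\F)\le0$, we have $\delta_H(\F)=0$. So $\F$ and $\E/\F$ are slope $H$-semistable of the same slope, and they have models by induction. After multiplication by a power of $\varpi$, which does not change the middle term, the extension class of $\E$ comes from an extension of these models. That extension is a model as required.
\end{proof}

\begin{Prop}\label{closed}
For $H\in\Delta$ and $\theta\in\Theta(H)$, we have $Z^\theta\subset Z^\circ$. Consequently, $Z\git_\theta G$ is the moduli space of $(H,\theta)$-semistable sheaves.
\end{Prop}

\begin{proof}
Let $z\in Z^\theta$. Choose a morphism $\Spec R\to Z^\theta$ which sends the closed point to $z$ and the generic point into $Z^\circ$. The generic point corresponds to an $(H,\theta)$-semistable sheaf $\E_K$. By Lemma~\ref{langton}, we may assume that it has a flat model $\E$ with slope $H$-semistable special fibre $\E_0$. We may also assume that the residue field of $R$ is algebraically closed.

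Choose $f\in\OO(Z)_{j\theta}$, $j>0$, which does not vanish at $\Phi\E_K$. The element $f(\Phi\E)\in R$ is well defined up to a unit. Among all models as above, take one for which its valuation is minimal. We claim that $\E_0$ is then $(H,\theta)$-semistable.

If not, there is a saturated $\F\subset\E_0$ with $\delta_H(\F)=0$ and $\theta(\F)>0$. The special fibre of $\E':=\ker(\E\to\E_0/\F)$ is an extension of $\F$ by $\E_0/\F$, so it is slope $H$-semistable. The module $\Phi\E'$ is the preimage of $\Phi\F$ in $\Phi\E$. Take bases of $\Phi\E$ adapted to $\Phi\F\subset\Phi\E_0$. Multiplying the basis vectors outside $\Phi\F$ by $\varpi$ gives bases of $\Phi\E'$. The transformation rule for $f$ and $\theta(\alpha)=0$ now yield
\[
f(\Phi\E)=\varpi^{\,j\theta(\F)}f(\Phi\E'),
\]
contrary to minimality.

We thus have two $R$-valued points of $Z^\theta$ whose generic modules are isomorphic. The quotient is separated, so the module of $z$ is S-equivalent to $\Phi\E_0$. Its orbit closure therefore contains $\operatorname{gr}\Phi\E_0\cong\Phi(\operatorname{gr}\E_0)$, which is a point of $Z^\circ$. As $Z^\circ$ is open and invariant, $z\in Z^\circ$. The last assertion follows from Proposition~\ref{match} and Lemma~\ref{embedding}.
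\end{proof}

\subsection{Proof of the Main Theorem}
Part i) was proved in Theorem~\ref{bounded} and Section~\ref{walls}. Propositions~\ref{match}(3) and~\ref{closed} give $\M_H=Z\git_{\theta(H)}G$, which is part ii).

For iii), put $\theta_0:=\theta(H_0)$, $\theta_1:=\theta(H_1)$, and $\theta_t:=(1-t)\theta_0+t\theta_1\in\Theta(H)$. The assertion on $\theta_0$ and $\theta_1$ is Proposition~\ref{match}(3). We now use the master space of Thaddeus \cite{Th}. Choose $c>0$ with $c\theta_0$ and $c\theta_1$ integral, and set
\[
\RR:=\bigoplus_{a,b\ge0}\OO(Z)_{c(a\theta_0+b\theta_1)} .
\]
This is the ring of invariants for an action of $G$ on $Z\times\mathbb A^2$, so it is finitely generated. Let $\fX:=\Proj\RR$ for the grading by $a+b$, and let $\fL$ be a sufficiently divisible twist of $\OO_\fX$. The grading by $b$ defines a linearized $\Gm$-action. Let $\sigma_t$ be the twist of this linearization whose invariants are the summands with $b=t(a+b)$. Then $\fX\git_{\sigma_t}\Gm=Z\git_{\theta_t}G$, and Proposition~\ref{closed} completes the proof.\qed

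\medskip
Let us spell out the flips. Write $\M^t$ for the quotient at $t$. Only finitely many affine functions $t\mapsto\theta_t(\F)$ arise from relevant subsheaves, so $\M^t$ changes at finitely many rational values of $t$. At such a value, the inclusions of semistable loci induce projective morphisms
\[
\M^{t-\eps}\longrightarrow\M^t\longleftarrow\M^{t+\eps},
\]
with only one arrow if $t$ is $0$ or $1$. They send the class of a sheaf to the class of the same sheaf, and they are isomorphisms over the stable locus of $\M^t$.

To obtain the Corollary, let $\Delta$ be the segment. Let $w$ consist of the zeros of those polynomials from i) which do not vanish identically on $\Delta$. For $H\in w$, the neighbourhood $\Delta(H)$ contains $H$ and meets the adjacent intervals, so iii) applies.

\section{Every flip occurs}

In this section, $k$ is an algebraically closed field and $N=\Pic X$.

\subsection{From quivers to vector bundles}
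Fix a finite quiver without oriented cycles, together with relations, that is, linear combinations of paths of positive length with common end points. Let $\mathcal A$ be the category of finite-dimensional representations satisfying the relations, and let $k_v$ be the simple object at the vertex $v$. Orlov \cite{Or} embeds $\mathcal A$ into the category of vector bundles on a tower of projective bundles. We modify his construction in order to control the slopes.

\begin{Prop}\label{orlov}
There are a smooth rational projective variety $X$ of dimension $n\ge2$ with $H^1(\OO_X)=0$, a polarization $H$, and an exact, fully faithful, $k$-linear functor $\Xi\colon\mathcal A\to\operatorname{Coh}X$ with the following properties.
\begin{enumerate}
\item The essential image of $\Xi$ is closed under extensions, and the $\LL_v:=\Xi k_v$ are line bundles.
\item The map $H'\mapsto(\LL_v.H'^{\,n-1})_v$ vanishes at $H$ and is a submersion there.
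\end{enumerate}
\end{Prop}

\begin{proof}
We add one vertex at a time, starting from $\PP^2$ for the empty quiver. Let $v$ be a source and $\mathcal A'$ the category of representations vanishing at $v$. Suppose that $X,H,\Xi$ have been found for $\mathcal A'$. Let $M\in\mathcal A'$ be the radical of the projective cover of $k_v$. An object of $\mathcal A$ is the same as a triple consisting of a vector space $V$, an object $M'\in\mathcal A'$, and a linear map $V\to\Hom(M,M')$.

Choose an ample line bundle $A$ such that $(\Xi M)^\vee\otimes A$ is globally generated and such that $H^0$ and $H^1$ of $\LL_w\otimes A^{-1}$ vanish for all $w\ne v$. There is an exact sequence
\[
0\to\Xi M\to A^{\oplus s}\to\mathscr V\to0
\]
with $\mathscr V$ locally free of rank at least two. For $M'\in\mathcal A'$, it gives $\Hom(\mathscr V,\Xi M')=0$ and $\Ext^1(\mathscr V,\Xi M')=\Hom(M,M')$.

Write $\PP(\cdot)$ for the bundle of lines. Let $X'$ be the blow-up of $\PP(A^{\oplus s})=X\times\PP^{s-1}$ along $\PP(\Xi M)$, with exceptional divisor $E$ and projection $\pi\colon X'\to X$. It is a projective bundle over $\PP(\mathscr V)$. Let $\LL_v$ be the pullback of the tautological subbundle from $\PP(\mathscr V)$. Its class is $A-h+E$, where $h$ is the hyperplane class of $\PP^{s-1}$. We have $R\pi_*\OO=\OO$, $R\pi_*\LL_v=0$, and $R\pi_*\LL_v^{-1}=\mathscr V^\vee$. Therefore $\pi^*$ preserves all $\Ext$ groups, and
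\begin{gather*}
\Ext^\bullet(\pi^*\Xi M',\LL_v)=0,\qquad\Ext^1(\LL_v,\LL_v)=0,\\
\Hom(\LL_v,\pi^*\Xi M')=0,\qquad\Ext^1(\LL_v,\pi^*\Xi M')=\Hom(M,M').
\end{gather*}
Hence the middle terms of the sequences $0\to\pi^*\Xi M'\to\E\to V\otimes\LL_v\to0$ form a full subcategory which is closed under extensions and equivalent to the category of triples. This extends $\pi^*\Xi$ to an exact, fully faithful functor on $\mathcal A$ which satisfies (1).

Put $n':=\dim X'=n+s-1$, and consider the classes $H'+th-\eps E$. For $\eps=0$, the degrees of $\pi^*\LL_w$ and $\LL_v$ are
\[
\tbinom{n'-1}{n-1}\,t^{s-1}\,\LL_w.H'^{\,n-1}\qquad\text{and}\qquad
t^{s-2}\Bigl(\tbinom{n'-1}{n-1}\,t\,A.H'^{\,n-1}-\tbinom{n'-1}{n}\,H'^{\,n}\Bigr).
\]
For $H'=H$, the former vanish identically and the latter has a simple zero $t_*>0$. So the degrees define a submersion in the variables $(H',t)$ at $(H,t_*)$. By the implicit function theorem, for small $\eps>0$ they have a common zero near $(H,t_*)$ at which they still define a submersion. The corresponding class is ample.
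\end{proof}

\begin{Lem}\label{transfer}
Let $\alpha\neq0$ be a dimension vector and $\theta$ a vector with $\theta(\alpha)=0$. There is a rational polarization $H'$ such that, for $M\in\mathcal A$ of dimension vector $\alpha$, the bundle $\Xi M$ is slope $H'$-stable if $M$ is $\theta$-stable, and is not slope $H'$-semistable if $M$ is not $\theta$-semistable. Moreover, $\Xi$ extends to flat families and identifies the deformation functors of $M$ and $\Xi M$.
\end{Lem}

\begin{proof}
Here, degree means $c_1.H^{n-1}$. Each $\Xi M$ is an iterated extension of line bundles of degree zero, hence slope $H$-semistable. We claim that every saturated $\F\subset\Xi M$ of degree zero comes from a submodule, and we argue by induction on the length of $M$. Take a simple submodule $k_v\subset M$. If $\F\cap\LL_v\ne0$, then $\LL_v\subset\F$, and we pass to $\F/\LL_v$. Otherwise $\F$ embeds into $\Xi(M/k_v)$. Its saturation there has degree zero, so the two agree in codimension one. They are equal, because $\F$ is reflexive. Thus $\F\cong\Xi M''$ for some $M''$, and full faithfulness proves the claim.

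Apply Section~\ref{walls} to $p=\sum\alpha_v\chi_{\LL_v}$ and a compact neighbourhood $\Delta$ of $H$. By Proposition~\ref{orlov}(2), there is an interior point $H'$ of $\Delta(H)$ at which $(\LL_v.H'^{\,n-1})_v$ is a small positive multiple of $\theta$. For $M'\subset M$ with $\theta(M')\ne0$, the sign of $\delta_{H'}(\Xi M')$ is that of $\theta(M')$. This persists when $H'$ is replaced by a nearby rational point. All saturated subsheaves not of the form $\Xi M'$ have $\delta_H<0$, hence $\delta_{H'}<0$. The first assertion follows.

Let $\Lambda$ be the path algebra modulo the relations. By exactness, $\Xi=\Xi(\Lambda)\otimes_\Lambda(\cdot)$ with $\Xi(\Lambda)$ flat over $\Lambda$, and this formula applies to families. A deformation of $\Xi M$ over an Artinian local $k$-algebra $R$ is, as a sheaf on $X$, an iterated extension of copies of $\Xi M$. So it has the form $\Xi\widetilde M$. Full faithfulness transports the action of $R$ to $\widetilde M$, and $\widetilde M$ is $R$-flat because $\Xi$ is exact and faithful. This gives the inverse map on deformations.
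\end{proof}

\subsection{Proof of the Converse Theorem}
We encode the given action by a quiver of sections, in the spirit of \cite{CS}. Let $\fL$ be the linearized ample line bundle. The ring $\RR:=k\oplus\bigoplus_{j>0}H^0(\fX,\fL^j)$ is graded by $\Z^2$, through $j$ and the weight of $\Gm$. The linearizations $\sigma_t$ correspond to the rational rays in the half plane $j>0$. Let $\fX_i$ be the semistable locus of $\sigma_{t_i}$ and $Y_i$ its quotient. Since $t_i$ is regular, this is a geometric quotient.

Choose $\gamma_i\in\Z^2$ on the ray of $t_i$. For a large integer $l$, all rays between $\gamma_0$ and $l\gamma_0-\gamma_1$ have semistable locus $\fX_0$, and all rays between $\gamma_1$ and $l\gamma_1-\gamma_0$ have semistable locus $\fX_1$. Put
\[
B:=\bigoplus_{(a,b)\in\Z^2}B_{(a,b)},\qquad B_{(a,b)}:=\RR_{a\gamma_0+b\gamma_1}.
\]
This algebra is finitely generated. After multiplying $\gamma_0$ and $\gamma_1$ by a common integer, we may assume that $\fX_0$ is the union of the affine open sets $\{\xi\eta\ne0\}$, where $\xi$ and $\eta$ run through bases of $B_{(1,0)}$ and $B_{(l,-1)}$. We assume the same for $\fX_1$, with $B_{(0,1)}$ and $B_{(-1,l)}$. As $(1,0)$ and $(l,-1)$ form a basis of $\Z^2$, the quotient $Y_0$ is covered by the open subschemes
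\[
Y_{\xi\eta}:=\Spec B[1/\xi\eta]_{(0,0)}\cong\Spec B/(\xi-1,\eta-1).
\]

Choose finitely many homogeneous generators of $B$ of non-zero degree, including the four bases above, and a large integer $c$. Consider the quiver with vertex set $\{0,\dots,c\}^2$ which has an arrow $v\to v+\deg g$, labelled $g$, for each generator $g$ and each $v$ for which both ends are vertices. It has no oriented cycles. As relations, we impose all linear combinations of paths with common end points which vanish in $B$. Let $\alpha:=(1,\dots,1)$. A point $y$ of $\Spec B$ with values in a $k$-algebra $R$ defines a module $M_y$, with $R$ at every vertex, in which the arrows labelled $g$ act by $g(y)$. Points in the same orbit of $\Gm^2$ give isomorphic modules. In particular, $M_y$ is defined up to isomorphism for $y\in\fX(k)$.

\begin{Lem}\label{box}
Let $c$ be large. Let $M$ be a module over $R$, free of rank one at each vertex, in which all arrows labelled $\xi$ or $\eta$ are invertible. Then $M\cong M_y$ for a unique $y\in Y_{\xi\eta}(R)$.
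\end{Lem}

\begin{proof}
Choose bases along each row so that all arrows $\xi$ act as $1$. Since $\xi\eta=\eta\xi$, the arrows $\eta$ between two adjacent rows then all act by the same unit. Rescaling the rows, we make these units $1$. The bases are now unique up to one common factor.

The initial vertices of the arrows labelled by a generator $g$ form a rectangle. For large $c$, it has more than $l$ columns, so it is connected under the steps $\pm(1,0)$ and $\pm(l,-1)$. Because $g$ commutes with $\xi$ and $\eta$, all arrows labelled $g$ act by the same element of $R$. Finally, $B$ is defined by finitely many homogeneous relations. For large $c$, all their monomials are represented by paths starting at a central vertex. So these elements of $R$ define a homomorphism $B/(\xi-1,\eta-1)\to R$.
\end{proof}

Let $\theta_0(M):=\sum(\dim M_v-\dim M_{v'})$, summed over all pairs of vertices with $v'-v\in\{(1,0),(l,-1)\}$. Let $y\in\fX_0(k)$. On a submodule of $M_y$, each summand is at most zero. These pairs connect the vertex set, so some summand is negative if the submodule is non-zero and proper. Thus $M_y$ is $\theta_0$-stable. Conversely, a semi-invariant of weight $j\theta_0$ pulls back to an element of $B$ of degree $j\sum(v'-v)$, and this degree lies between the rays of $(1,0)$ and $(l,-1)$. So $M_y$ is $\theta_0$-semistable only if $y\in\fX_0$. We define $\theta_1$ in the same way, using $(0,1)$ and $(-1,l)$.

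Take $X$ and $\Xi$ from Proposition~\ref{orlov}. Let $H_i$ be the polarization which Lemma~\ref{transfer} attaches to $\theta_i$, and put $\E_y:=\Xi M_y$. The assertions on semistability follow.

The tautological families on the charts $Y_{\xi\eta}$ are isomorphic on the overlaps. So they define a morphism from $Y_0$ to the stable locus of $\M_{H_0}(p)$. By Lemma~\ref{box}, it is injective on closed points. The completed local rings of the stable locus pro-represent the deformation functors of the sheaves (\cite{HL}, Thm.~4.5.1; in arbitrary characteristic this follows from \cite{Mar}, Prop.~6.4). By Lemmas~\ref{transfer} and~\ref{box}, our morphism is therefore \'etale. Hence it is an open immersion, and its image is closed because $Y_0$ is projective. The same argument applies to $Y_1$.

It remains to treat a birational map $Y_0\dashrightarrow Y_1$ of projective varieties. We need a projective variety with a $\Gm$-action of which $Y_0$ and $Y_1$ are quotients at regular values, that is, a birational cobordism as in \cite{Wl}. Here is a direct construction.

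Identify both function fields with one field $K$. Choose finite-dimensional subspaces $V_i\subset K$ which contain $1$ and define projective embeddings of the $Y_i$. Taking common denominators, we find $e\ge1$ and $f_0,f_1\in K^*$ with $f_0V_1\subset V_0^e$ and $f_1V_0\subset V_1^e$. For $l:=e+1$, it follows that
\begin{equation}\label{eq:cob}
f_0V_1\subset V_0^{\,l},\qquad f_0^{\,l}f_1\in(f_0V_1)^l\subset V_0^{\,l^2-1},
\end{equation}
and likewise with the indices exchanged. Let $\RR\subset K[u_0^{\pm1},u_1^{\pm1}]$ be the $k$-algebra generated by
\[
V_0u_0,\qquad V_1u_1,\qquad\eta:=f_0u_0^{\,l}u_1^{-1},\qquad f_1u_0^{-1}u_1^{\,l}.
\]
Let $\fX:=\Proj\RR$ for the total degree, with $\Gm$ acting through the degree in $u_1$.

Consider a ray strictly between $(1,0)$ and $(l,-1)$. A point is semistable for it exactly when $\eta$ and one of the other generators do not vanish there. By \eqref{eq:cob}, the other generator can be taken to be $\xi=xu_0$ with $0\ne x\in V_0$. Again by \eqref{eq:cob}, $\RR[1/\xi\eta]_{(0,0)}=k[V_0/x]$. So these rays are regular and their quotient is $Y_0$. By symmetry, the rays strictly between $(0,1)$ and $(-1,l)$ give $Y_1$. The induced birational map is the identity on $K$, and the first part of the theorem applies.\qed

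\end{document}
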